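\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\Zhat{{\widehat{\Z}}}
\def\Fhat{{\widehat{F}}}
\def\Phat{{\widehat{P}}}
\def\cO{{\mathcal O}}
\def\G{{\Gamma}}
\def\GT{{\widehat{\mathrm{GT}}}}
\def\GTA{{\mathrm{GTA}}}
\def\GTK{{\mathrm{GTK}}}
\def\GL{{\mathrm{GL}}}
\def\SL{{\mathrm{SL}}}
\def\MT{{\mathrm{MT}}}
\def\Gm{{\mathbb{G}_m}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\diag{\operatorname{diag}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}

\title[The Profinite Kashiwara--Vergne Equation]{The Profinite Kashiwara--Vergne Equation and the Gauss Multiplication Formula}
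\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Grothendieck--Teichm\"uller group, hyperadelic gamma function, Kashiwara--Vergne problem, dessins d'enfants}

\begin{abstract}
We prove that every element of the profinite Grothendieck--Teichm\"uller group $\GT$ satisfies the Jacobian equation of Kashiwara and Vergne in all $p$-adic representations of the fundamental group of $\P^1-\{0,1,\infty\}$. It follows that the hyperadelic gamma function obeys the Gauss multiplication formula on all of $\GT$. So Ihara's subgroup $\GTA$ is the whole group, which answers a question of his. We also deduce that Zapponi's Galois invariant of plane trees is an invariant of $\GT$, and that Galois has finite index in the image of $\GT$ on each Tate module of a Fermat jacobian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Fhat_2$ be the free profinite group on $x$ and $y$, viewed as the geometric fundamental group of $X=\P^1-\{0,1,\infty\}$. The group $\GT$ consists of the automorphisms
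$$
\sigma : x\mapsto x^\lambda,\quad y\mapsto f^{-1}y^\lambda f,\qquad \lambda\in\Zhat^\times,\quad f\in[\Fhat_2,\Fhat_2],
$$
for which $(\lambda,f)$ satisfies Drinfeld's hexagon and pentagon equations \cite{drinfeld}. It contains the absolute Galois group $G_\Q$ \cite{ihara:emb}, and the basic question is whether it is larger. One way to test this is to take an arithmetic theorem about the Galois action and ask whether it survives on $\GT$. We are concerned with a test of this kind proposed by Ihara.

Define the Fox derivatives of $f$ by $f-1=f_x(x-1)+f_y(y-1)$, and set
$$
\psi_\sigma = 1+f_y\,(y-1)\in\Zhat[[\Fhat_2]].
$$
The image $\beta_\sigma(a,b)$ of $\psi_\sigma$ in the commutative ring $\Zhat[[\Zhat^2]]$ is the {\em adelic beta function}. For Frobenius elements, its values at roots of unity are essentially Jacobi sums. Fix a prime $p$ and let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. There is a unit $\G_\sigma(s)$ of $W[[\Zhat]]$ such that
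\begin{equation}
\label{eqn:abelian}
\beta_\sigma(a,b)=\G_\sigma(a)\G_\sigma(b)/\G_\sigma(ab).
\end{equation}
It is unique up to a factor $s^e$ with $e\in\Zhat$. These units, for all $p$, make up the {\em hyperadelic gamma function}, which interpolates Gauss sums. It was constructed for $G_\Q$ by Anderson \cite{anderson} and for $\GT$ by Ihara \cite{ihara:1}.

Map $\Fhat_2$ to the wreath product $\Zhat^{\Z/n}\rtimes\Z/n$ by sending $x$ to the generator of $\Z/n$ and $y$ to the basis vector indexed by $0$. The image of $f$ lies in $\Zhat^{\Z/n}$. Let $\kappa_n=\kappa_n(\sigma)$ be its coordinate at $0$. On $G_\Q$ this is, up to sign, the Kummer cocycle of the positive real roots of $n$.

\begin{bigtheorem}
\label{thm:gauss}
For all $\sigma\in\GT$, all primes $p$ and all $n\ge 1$,
\begin{equation}
\label{eqn:gauss}
\prod_{\zeta^n=1}\frac{\G_\sigma(\zeta s)}{\G_\sigma(\zeta)} = s^{-n\kappa_n(\sigma)}\,\G_\sigma(s^n).
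\end{equation}
\end{bigtheorem}

This is the analogue of Gauss's multiplication formula.\footnote{Other normalizations of $\G_\sigma$ are obtained by inverting it, by replacing $s$ by $s^u$ with $u\in\Zhat^\times$, or by multiplying it by $s^e$ or by $(s^\lambda-1)/\lambda(s-1)$. The first two rescale the exponent $\kappa_n$, and the others leave (\ref{eqn:gauss}) unchanged.} Anderson proved it for $\sigma\in G_\Q$, where it reflects the Hasse--Davenport relation. Ihara \cite{ihara:1,ihara:2} asked whether it follows from the defining equations of $\GT$, and he introduced the subgroup $G_\Q\subseteq\GTA\subseteq\GT$ that it defines. See also the problem list \cite{lochak-schneps}.

\begin{bigcorollary}
$\GTA=\GT$.
\end{bigcorollary}

Two partial results were known. Ihara defined a second subgroup $\GTK$ by geometric relations that imply the logarithmic derivative of (\ref{eqn:gauss}), and Enriquez \cite{enriquez} proved that $\GTK=\GT$. Furusho \cite{furusho} obtained (\ref{eqn:gauss}) when $n$ is a power of $2$, assuming additional geometric relations. Passing to the logarithmic derivative loses a great deal. The ring $W[[\Zhat]]$ is a product of power series rings, one for each root of unity of order prime to $p$, and differentiation discards a constant in every factor.

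We deduce Theorem~\ref{thm:gauss} from a non-commutative form of (\ref{eqn:abelian}). Let $\cO$ be the integral closure of $W$ in an algebraic closure of its fraction field. Any two matrices $A,C\in\GL_r(\cO)$ define a continuous representation $\rho$ of $\Fhat_2$ with $\rho(x)=A$ and $\rho(y)=C$. Set
$$
\beta_\sigma(A,C)=\det\rho(\psi_\sigma).
$$

\begin{bigtheorem}
\label{thm:kv}
For all $\sigma\in\GT$, all $r\ge1$ and all $A,C\in\GL_r(\cO)$,
$$
\beta_\sigma(A,C)=\frac{\det\G_\sigma(A)\,\det\G_\sigma(C)}{\det\G_\sigma(AC)}.
$$
\end{bigtheorem}

Up to an elementary factor, the left side is the {\em Jacobian} $J(\sigma,\rho)$, the determinant of the map that $\sigma$ induces on the cohomology of $X$ relative to a base point, with coefficients in $\rho$. The theorem says that the Jacobian is a product of local terms, one for each puncture. For automorphisms of the unipotent completion, this is the second Kashiwara--Vergne equation. It was proved for the prounipotent Grothendieck--Teichm\"uller group by Alekseev and Torossian \cite{at} and by Alekseev, Enriquez and Torossian \cite{aet}. Their results concern a formal neighbourhood of the trivial representation, whereas we need arbitrary finite monodromy. For Galois elements, the theorem should be compared with the product formula for epsilon factors \cite{laumon}.

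The equation passes to covers of $X$ of any genus, with the same local term at every puncture.

\begin{bigcorollary}
\label{cor:genus}
Let $\sigma\in\GT$. Let $U\subseteq\Fhat_2$ be the fundamental group of a finite connected cover $Y$ of $X$, and let $\gamma_1,\dots,\gamma_h\in U$ be positive loops about the punctures of $Y$. There are $\epsilon\in\cO^\times$ and $w\in U$ such that the Jacobian of $\sigma:\sigma^{-1}(U)\to U$ at every representation $\rho:U\to\GL_r(\cO)$ is
$$
\epsilon^r\,\det\rho(w)\,\prod_{i=1}^h\det\G_\sigma\big(\rho(\gamma_i^{-1})\big)^{-1}.
$$
\end{bigcorollary}

Theorem~\ref{thm:kv} settles a second test, which concerns dessins d'enfants. A {\em flower} of type $a_1<\dots<a_n$ is a bicoloured plane tree with a black centre joined to $n$ white vertices of valencies $a_1,\dots,a_n$, all other vertices being black leaves. Suppose that $n\ge3$ is odd. The cyclic order of the white vertices about the centre of a flower $T$ then has a well-defined sign, $\sgn T$. Put
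$$
M=(a_1+\dots+a_n)\,a_1\cdots a_n.
$$
Zapponi \cite{zapponi}, confirming a conjecture of Kochetkov, proved that $\sgn T$ is a Galois invariant when $(-1)^{(n-1)/2}M$ is a square. His proof uses the algebraic coordinates of the vertices, and so does not apply to $\GT$.

\begin{bigtheorem}
\label{thm:flowers}
For all $\sigma\in\GT$ and all flowers $T$ of this type,
$$
\sgn T^\sigma=(-1)^{\kappa_M(\sigma)+\frac{\lambda-1}{2}\frac{n-1}{2}}\,\sgn T.
$$
In particular, $\sgn T$ is an invariant of $\GT$ whenever $(-1)^{(n-1)/2}M$ is a square.
\end{bigtheorem}

For example, the $24$ flowers of type $(2,3,4,5,6)$ form two Galois orbits of size $12$ \cite{schneps}. Here $M=120^2$, so these are also the orbits of $\GT$.

Our last result concerns the Fermat curve of degree $N\ge3$. Its affine part is the cover of $X$ with group $(\Z/N)^2$, so $\GT$ acts on the $p$-adic Tate module of its jacobian.

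\begin{bigcorollary}
\label{cor:fermat}
For all $N$ and $p$, the image of $G_\Q$ in the automorphism group of this Tate module has finite index in the image of $\GT$.
\end{bigcorollary}

The question of a profinite Jacobian equation is suggested by Hain's work \cite{hain} on the Turaev cobracket, whose invariance is another form of the second Kashiwara--Vergne equation \cite{akkn}. He describes the cobracket of a framed curve homologically, using only the square of the curve, its diagonal and the framing. Hodge theory respects these data, so the unipotent radical of the Mumford--Tate group satisfies the Kashiwara--Vergne equations. Our proof also involves the complement of the diagonal, through the pentagon equation. For our curve, $X^2-\Delta$ is the moduli space $\mathcal M_{0,5}$, and $\GT$ acts on its full profinite fundamental group. We use determinants in place of the cobracket, so as to keep the constants that differentiation discards. There are three steps.
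\begin{enumerate}
\item We describe $\beta_\sigma$ homologically (Section~\ref{sec:homological}). A basis of the fundamental group plays the part of the framing.
\item We compute the Jacobian of $\sigma$ on a fiber of $X^2-\Delta\to X$ at the two ends of the unit interval. Comparing the answers gives a $2$-cocycle on $\GL_r(\cO)$ (Section~\ref{sec:diagonal}).
\item We show that this cocycle is determined by its restriction to $\GL_1$, because $K_2(\cO)$ is generated by symbols (Section~\ref{sec:proof}).
\end{enumerate}
The passage from the pentagon to a cocycle in step (2) is modelled on the prounipotent argument of \cite{at,aet}, and in rank one it goes back to \cite{ihara:1}. To our knowledge, step (3) is new. The applications occupy Sections~\ref{sec:gauss}--\ref{sec:fermat}.

\section{Notation and Conventions}

We fix $\sigma=(\lambda,f)\in\GT$ and often drop it from the notation. Set $m=(\lambda-1)/2\in\Zhat$ and
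$$
[\lambda]_s=(s^\lambda-1)/(s-1)\in\Zhat[[\Zhat]]^\times.
$$
Morphisms in a groupoid are composed as functions, and $\Ad(u)$ is the map $g\mapsto ugu^{-1}$.

\subsection{Representations}

The ring $\cO$ is a valuation ring. It has infinite residue field and algebraically closed fraction field. Any finite subset of $\GL_r(\cO)$ lies in $\GL_r(\cO')$ for a finite extension $\cO'$ of $W$, and the groups $\GL_r(\cO'/p^k)$ are locally finite. So if $F$ is a free group of finite rank, every homomorphism $F\to\GL_r(\cO)$ extends continuously to $\Fhat$ and to $W[[\Fhat]]$. These extensions are what we mean by {\em representations} of $\Fhat$.

In particular, $g(A)$ is defined for $g\in W[[\Zhat]]$ and $A\in\GL_r(\cO)$. Since $\cO$ is a valuation ring, an eigenvector of $A$ can be scaled to be part of a basis of $\cO^r$. Hence $A$ is conjugate in $\GL_r(\cO)$ to an upper triangular matrix, and $\det g(A)$ is the product of the values of $g$ at the eigenvalues of $A$.

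An element of $W[[\Zhat^k]]$ is determined by its values at $k$-tuples of roots of unity. It is a unit if and only if all these values are units.

\subsection{Monomials}

A {\em monomial} is a function $\rho\mapsto\det\rho(w)$ on the representations of $\Fhat$, where $w\in\Fhat$ does not depend on $\rho$ or on its rank. It depends only on the image of $w$ in the abelianization. We write $\sim$ for equality up to a monomial factor. Note that $\det\rho(f)=1$.

\section{Preliminaries}

We use the description of $\GT$ by parenthesized braids \cite[\S4]{drinfeld}, \cite{horel}. Consider the groupoids whose objects are the parenthesized orderings of a finite set of strands, and whose morphisms are the braids between them. One can substitute a parenthesized braid for a strand of another, and one can delete a strand. {\em Doubling} a strand means substituting the trivial braid on two strands for it.

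The element $\sigma$ acts on the profinite completions of these groupoids by automorphisms that fix the objects and commute with substitution and deletion. It raises the full twist of two strands to the power $\lambda$. If $a:((01)2)\to(0(12))$ is the trivial braid and $t_{ij}$ is the full twist of the adjacent strands $i$ and $j$, then
$$
\sigma(a)=a\,f(t_{01},t_{12}).
$$

Number the strands $0,1,\dots,n$. The pure braid group on them is $F_n\rtimes P_n$. Here $P_n$ consists of the braids that leave strand $0$ alone, and $F_n$ is the kernel of deleting strand $0$. The profinite completion is $\Fhat_n\rtimes\Phat_n$. The group $F_n$ is free on $x_1,\dots,x_n$, where $x_k$ carries strand $0$ past strands $1,\dots,k-1$, once around strand $k$, and back. We choose the side on which strand $0$ passes so that $x_1\cdots x_n$ is the loop around all the other strands. Doubling strand $k$ then replaces $x_k$ by $x_kx_{k+1}$.

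When $n=2$, we identify this group with the fundamental group of $X$ by setting
$$
x=x_1,\qquad y=(x_1x_2)^{-1}.
$$
Let $\alpha$ be the automorphism of $\Fhat_2$ by which $\sigma$ acts at the object $(0(12))$.

\begin{lemma}
We have $\alpha(x)=fx^\lambda f^{-1}$ and $\alpha(y)=y^\lambda$, where $f=f(x,y)$.
\end{lemma}

\begin{proof}
The braid $x_1x_2$ is obtained from the full twist of two strands by doubling, which gives the second formula. The element $x$ is $a\,t_{01}a^{-1}$, and $\sigma$ takes it to $a\,f(t_{01},t_{12})\,t_{01}^\lambda\,f(t_{01},t_{12})^{-1}a^{-1}$. Now $t_{12}$ is the product of $y$ and the full twist of all three strands, which is central. Since $f$ lies in the commutator subgroup, $f(t_{01},t_{12})=f(x,y)$.
\end{proof}

\section{A Homological Description of the Beta Function}
\label{sec:homological}

Let $\rho$ be a representation of $\Fhat$ on $V=\cO^r$. Let $Z(\rho)$ be the module of continuous crossed homomorphisms $c:\Fhat\to V$, so that $c(gh)=c(g)+\rho(g)c(h)$. If $F$ is the fundamental group of a punctured surface, $Z(\rho)$ is the first cohomology of the surface relative to its base point, with coefficients in $\rho$. Evaluation on a basis of the discrete group $F$ identifies $Z(\rho)$ with a sum of copies of $V$.

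Let $\theta:\Fhat'\to\Fhat$ be a continuous isomorphism, and choose bases of $F'$ and $F$. The {\em Jacobian} $J(\theta,\rho)\in\cO^\times$ is the determinant of
$$
Z(\rho)\to Z(\rho\theta),\qquad c\mapsto c\circ\theta.
$$
It obeys the chain rule
\begin{equation}
\label{eqn:chain}
J(\theta\theta',\rho)=J(\theta,\rho)\,J(\theta',\rho\theta).
\end{equation}
For an automorphism we use the same basis on both sides.

\begin{lemma}
\label{lem:monomial}
\begin{enumerate}
\item If $\theta$ is an automorphism of the discrete group $F$, then $J(\theta,\rho)\sim(\pm1)^r$, where $\pm1$ is the determinant of $\theta$ on $H_1(F)$.
\item Up to a monomial, the Jacobian of an automorphism of $\Fhat$ does not depend on the basis of $F$.
\item If $b\in\Phat_n$, the automorphism $\Ad(b)$ of $\Fhat_n$ satisfies $J(\Ad(b),\rho)\sim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eqn:chain}), it suffices to check (1) on Nielsen's generators of the automorphism group. Exchanging two basis elements has Jacobian $(-1)^r$. The map $x_1\mapsto x_1^{-1}$ has Jacobian $(-1)^r\det\rho(x_1^{-1})$, and $x_1\mapsto x_1x_2$ has Jacobian $1$.

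By (1), a change of basis multiplies the volume element of $Z(\rho)$ by $(\pm1)^r\det\rho(w)$ for some $w\in F$. It multiplies that of $Z(\rho\theta)$ by $(\pm1)^r\det\rho(\theta w)$. The signs cancel, which proves (2).

For (3), choose $b_i\in P_n$ converging to $b$. Pure braids act trivially on $H_1(F_n)$, so $J(\Ad(b_i),\rho)=\det\rho(w_i)$ for some $w_i$ independent of $\rho$. After passing to a subsequence, the $w_i$ converge to some $w\in\Fhat_n$. Since $c(b_ix_kb_i^{-1})$ converges to $c(bx_kb^{-1})$ for each $c\in Z(\rho)$, we obtain $J(\Ad(b),\rho)=\det\rho(w)$.
\end{proof}

Let $\rho$ be the representation of $\Fhat_2$ with $\rho(x_1)=A$ and $\rho(x_2)=B$. A crossed homomorphism $c$ that vanishes on $x_1x_2$ is determined by $c(x_1)$, and $c\circ\alpha$ also vanishes on $x_1x_2$. Define $j(A,B)\in\cO^\times$ to be the determinant of the resulting automorphism $c(x_1)\mapsto c(\alpha x_1)$ of $V$.

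\begin{proposition}
\label{prop:homological}
Set $C=\rho(y)=(AB)^{-1}$. Then
$$
j(A,B)=\det[\lambda]_A\;\beta_\sigma(A,C),
$$
and, in the basis $x,y$,
$$
J(\sigma,\rho)=\det[\lambda]_A\,\det[\lambda]_C\;\beta_\sigma(A,C).
$$
\end{proposition}

\begin{proof}
We omit $\rho$ from the notation. Every crossed homomorphism satisfies $c(f)=f_xc(x)+f_yc(y)$. If $c(y)=0$, then
\begin{align*}
c(fx^\lambda f^{-1})&=(1-fx^\lambda f^{-1})c(f)+f[\lambda]_xc(x)\\
&=f[\lambda]_x\big(1-(x-1)f^{-1}f_x\big)c(x).
\end{align*}
Since $\det(1-PQ)=\det(1-QP)$ and $\det f=1$, the last bracket has the same determinant as $f-f_x(x-1)=\psi_\sigma$. This proves the first formula.

For the second, $c(\sigma x)=[\lambda]_xc(x)$, so the matrix of $c\mapsto c\circ\sigma$ is block triangular. Its other diagonal block is found by taking $c(x)=0$, in which case
$$
c(f^{-1}y^\lambda f)=f^{-1}[\lambda]_y\big(1+(y-1)f_y\big)c(y). \qedhere
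$$
\end{proof}

The two expressions for $\psi_\sigma$ show that $\beta_\sigma(A,1)=\beta_\sigma(1,C)=1$. Therefore
\begin{equation}
\label{eqn:special}
j(1,B)=\lambda^r\quad\text{and}\quad j(A,A^{-1})=\det[\lambda]_A.
\end{equation}

\section{The Complement of the Diagonal}
\label{sec:diagonal}

Modulo its centre, $F_3\rtimes P_3$ is the fundamental group of $X^2-\Delta$, and $F_3$ is that of a fiber of $X^2-\Delta\to X$. At each end of the unit interval the fiber degenerates into two copies of $X$. These degenerations correspond to the objects
$$
(0((12)3))\quad\text{and}\quad(0(1(23))).
$$
Let $\alpha_1$ and $\alpha_2$ be the automorphisms of $\Fhat_3\rtimes\Phat_3$ by which $\sigma$ acts at these objects. Both preserve $\Fhat_3$ and $\Phat_3$, as $\sigma$ commutes with deletion and substitution. The components of the degenerate fibers give four homomorphisms $\Fhat_2\to\Fhat_3$:
\begin{align*}
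d_1&:(x_1,x_2)\mapsto(x_1x_2,x_3), & i_1&:(x_1,x_2)\mapsto(x_1,x_2),\\
d_2&:(x_1,x_2)\mapsto(x_1,x_2x_3), & i_2&:(x_1,x_2)\mapsto(x_2,x_3).
\end{align*}

\begin{lemma}
\label{lem:gluing}
There are $u_1,u_2\in\Fhat_2$ and $b\in\Phat_3$ such that, for $k=1,2$,
$$
\alpha_k\circ d_k=d_k\circ\alpha,\qquad \alpha_k\circ i_k=\Ad(d_ku_k)\circ i_k\circ\alpha,
$$
and $\alpha_2=\alpha_1\circ\Ad(b)$.
\end{lemma}

\begin{proof}
The first identity holds because $d_k$ doubles strand $k$.

Let $w_1:(0(12))\to((01)2)$ be the trivial braid, and let $w_2:(0(12))\to(1(02))$ carry strand $0$ past strand $1$. Deleting strand $0$ turns $w_k$ into an identity morphism. So $u_k=\sigma(w_k)^{-1}w_k$ lies in $\Fhat_2$. Let $w$ be $w_k$ with strand $k$ doubled. Then $\sigma(w)^{-1}w=d_ku_k$. The target of $w$ is $((0(12))3)$ or $(1(0(23)))$, and so contains a copy of $(0(12))$. For $g\in\Fhat_2$, let $g'$ be the automorphism of the target obtained by substituting $g$ in this copy. Then $i_k(g)=w^{-1}g'w$ and $\sigma(g')=\alpha(g)'$. Applying $\sigma$ gives
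$$
\alpha_k(i_kg)=\sigma(w)^{-1}\alpha(g)'\sigma(w)=\Ad(d_ku_k)\big(i_k\alpha(g)\big).
$$

The trivial braid from $(0((12)3))$ to $(0(1(23)))$ is a copy of $a$ on the strands $1,2,3$. Hence $\alpha_2=\Ad(b')\circ\alpha_1$, where $b'=f(t_{12},t_{23})\in\Phat_3$. Take $b=\alpha_1^{-1}(b')$.
\end{proof}

It matters that $\Ad(b)$ stands on the right. This lets us compare the Jacobians of $\alpha_1$ and $\alpha_2$ at the same representation, even though braids move representations.

\begin{proposition}
\label{prop:cocycle}
There is an $e\in\Zhat$ such that
$$
\omega(A,B)=\lambda^{-r}(\det A)^{-e}j(A,B)
$$
is a normalized $2$-cocycle on $\GL_r(\cO)$ for every $r$. That is, $\omega(1,B)=\omega(A,1)=1$ and
$$
\omega(A,B)\,\omega(AB,C)=\omega(A,BC)\,\omega(B,C).
$$
\end{proposition}

\begin{proof}
Let $\rho$ send $x_1,x_2,x_3$ to $A,B,C$. We compute $J(\alpha_k,\rho)$ in the basis
$$
x_1x_2x_3,\quad d_k(x_1),\quad i_k(x_1)
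$$
of $F_3$. The first element is $d_k(x_1x_2)$, which $\alpha_k$ raises to the power $\lambda$. The first two elements generate the image of $d_k$, on which $\alpha_k$ acts as $\alpha$. So the matrix is block triangular, and its first two diagonal blocks have determinants $\det[\lambda]_{ABC}$ and $j(\rho d_kx_1,\rho d_kx_2)$.

To find the third block, take $c$ vanishing on the image of $d_k$. This image contains $d_ku_k$, so Lemma~\ref{lem:gluing} gives
$$
c(\alpha_ki_kx_1)=\rho(d_ku_k)\,c(i_k\alpha x_1).
$$
The image also contains $i_k(x_1x_2)$, so $c\circ i_k$ vanishes on $x_1x_2$. The third block therefore has determinant $\det\rho(d_ku_k)\,j(\rho i_kx_1,\rho i_kx_2)$. By Lemma~\ref{lem:monomial}(2), in any basis,
\begin{align*}
J(\alpha_1,\rho)&\sim\det[\lambda]_{ABC}\;j(AB,C)\,j(A,B),\\
J(\alpha_2,\rho)&\sim\det[\lambda]_{ABC}\;j(A,BC)\,j(B,C).
\end{align*}
On the other hand, the chain rule and Lemma~\ref{lem:monomial}(3) give
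$$
J(\alpha_2,\rho)=J(\alpha_1,\rho)\,J(\Ad(b),\rho\alpha_1)\sim J(\alpha_1,\rho).
$$
So there are $e,e',e''\in\Zhat$, independent of $r$ and $\rho$, with
$$
j(A,B)\,j(AB,C)=j(A,BC)\,j(B,C)\,(\det A)^e(\det B)^{e'}(\det C)^{e''}.
$$
Taking $A=1$ and using (\ref{eqn:special}) shows that $e'=e''=0$. What remains is the cocycle identity for $\omega$. Finally, $\omega(1,B)=1$ by (\ref{eqn:special}), and the case $B=C=1$ of the identity gives $\omega(A,1)=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:kv}}
\label{sec:proof}

\subsection{Rank one}

The next lemma amounts to Ihara's factorization (\ref{eqn:abelian}). We include a proof so that nothing depends on a comparison of conventions.

\begin{lemma}
\label{lem:rank1}
There is a unit $g$ of $W[[\Zhat]]$ with $\omega(a,b)=g(a)g(b)/g(ab)$ for all $a,b\in\cO^\times$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:homological}, $\omega(a,b)$ is given by a unit of $W[[\Zhat^2]]$. The commutator $\omega(a,b)/\omega(b,a)$ is bimultiplicative. The group of roots of unity is divisible and torsion, so the commutator is trivial on it. Thus $\omega$ is symmetric.

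For each $n$, it therefore defines a commutative extension of the group scheme $\mu_n$ by $\Gm$ over $W$. By \cite{waterhouse},
$$
\Ext^1_W(\mu_n,\Gm)\cong H^1(\operatorname{Spec}W,\Z/n),
$$
and this vanishes because $W$ is strictly henselian. So the required equation has a solution in $W[\Z/n]^\times$. The solutions form a torsor under the finite group of characters of $\mu_n$. An inverse limit of non-empty finite sets is non-empty, and this gives $g$.
\end{proof}

\subsection{Cocycles on the general linear group}

Let $\GL(\cO)$ be the union of the $\GL_r(\cO)$. Since $\cO$ is local, $\SL(\cO)$ is generated by elementary matrices and is perfect. The kernel of its universal central extension is $K_2(\cO)$. We use the theorem of Stein \cite{stein} (see also \cite[Ch.~III, \S5]{weibel}) that $K_2$ of a commutative local ring with infinite residue field is generated by the Steinberg symbols. The symbol $\{u,v\}$ is the commutator of lifts of $\diag(u,u^{-1},1)$ and $\diag(v,1,v^{-1})$.

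\begin{proposition}
\label{prop:k2}
Let $\nu$ be a normalized $2$-cocycle on $\GL(\cO)$ with values in $\cO^\times$. Suppose that $\nu$ is invariant under simultaneous conjugation, and that $\nu(A,B)=1$ when $A$ and $B$ are both upper triangular. Then $\nu=1$.
\end{proposition}

\begin{proof}
Let $E$ be the central extension defined by $\nu$. It has a section $s$ with $s(A)s(B)=\nu(A,B)s(AB)$. The universal central extension of $\SL(\cO)$ maps to $E$. Lifts of diagonal matrices commute in $E$, so this map kills the symbols, and hence $K_2(\cO)$. Thus $E$ has a splitting $t$ over $\SL(\cO)$.

This splitting is unique because $\SL(\cO)$ is perfect. It therefore commutes with conjugation by $E$. So it extends to a splitting over $\GL(\cO)=\SL(\cO)\rtimes\GL_1(\cO)$ that agrees with $s$ on $\GL_1(\cO)$. Write $s(A)=\gamma(A)t(A)$. Then
$$
\nu(A,B)=\gamma(A)\gamma(B)/\gamma(AB),
$$
and $\gamma=1$ on $\GL_1(\cO)$.

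Let $P\in\GL_r(\cO)$. As $\nu$ is invariant under conjugation, $A\mapsto\gamma(PAP^{-1})/\gamma(A)$ is a homomorphism, so it factors through the determinant. It is trivial on the matrices $\diag(1_r,u)$, which commute with $P$. Hence it is trivial, and $\gamma$ is a class function.

The restriction of $\gamma$ to the upper triangular group is a homomorphism. It kills the diagonal matrices, since they are products of diagonal conjugates of elements of $\GL_1(\cO)$. It also kills the elementary upper triangular matrices. Indeed, there is a unit $u$ with $u-1$ a unit, so each of them is a commutator in the upper triangular group. Thus $\gamma=1$ on all upper triangular matrices. Every matrix is conjugate to one of these, so $\gamma=1$.
\end{proof}

\subsection{Conclusion of the proof}

Set $G(A)=\det g(A)$ and
$$
\nu(A,B)=\omega(A,B)\,G(AB)/G(A)G(B).
$$
This is a normalized $2$-cocycle on each $\GL_r(\cO)$. By Proposition~\ref{prop:homological}, it has the form $\det\rho(\phi)$ for a fixed $\phi\in W[[\Fhat_2]]$. It is therefore invariant under conjugation and multiplicative on block triangular pairs. It equals $1$ in rank one, by Lemma~\ref{lem:rank1}. So it is compatible with the inclusions $\GL_r\subset\GL_{r+1}$ and is trivial on upper triangular pairs. Proposition~\ref{prop:k2} gives $\nu=1$. That is,
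\begin{equation}
\label{eqn:j}
j(A,B)=\lambda^r(\det A)^e\,G(A)G(B)/G(AB).
\end{equation}
Taking $B=A^{-1}$ and using (\ref{eqn:special}), we obtain
\begin{equation}
\label{eqn:prereflection}
\det[\lambda]_A=\lambda^r(\det A)^e\,G(A)G(A^{-1}).
\end{equation}
Now take $B=A^{-1}C^{-1}$ in (\ref{eqn:j}) and divide by (\ref{eqn:prereflection}). By Proposition~\ref{prop:homologICAL} the result is
$$
\beta_\sigma(A,C)=\frac{G((CA)^{-1})}{G(A^{-1})\,G(C^{-1})}.
$$
The rank one case shows that we may take $\G_\sigma(s)=1/g(s^{-1})$. Since $CA$ is conjugate to $AC$, Theorem~\ref{thm:kv} follows. \qed

\medskip

We record one consequence. Since $[\lambda]_{s^{-1}}=s^{1-\lambda}[\lambda]_s$, comparing (\ref{eqn:prereflection}) at $s$ and at $s^{-1}$ shows that $e=m$. This recovers the known reflection formula
\begin{equation}
\label{eqn:reflection}
\G(s)\G(s^{-1})=\lambda s^m/[\lambda]_s.
\end{equation}

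\section{Proof of Theorem~\ref{thm:gauss}}
\label{sec:gauss}

For $c\in\cO^\times$ set
$$
N_n(c)=\prod_{s^n=c}\G(s),\qquad N_n=N_n(1).
$$
Index the basis $e_i$ of $\cO^n$ by $\Z/n$. Let $\rho(x)=A$ be the permutation matrix $e_i\mapsto e_{i+1}$. Let $\rho(y)=C$ multiply $e_0$ by $c$ and fix the other $e_i$. By the definition of $\kappa_n$, the matrix $\rho(f)$ is diagonal and $\rho(f)_{00}=c^{\kappa_n}$.

The only non-zero entry of $C-1$ is in position $(0,0)$. Therefore
$$
\beta_\sigma(A,C)=1+(c-1)\rho(f_y)_{00}.
$$
Apply the identity $f-1=f_x(x-1)+f_y(y-1)$ to the vector $v=\sum e_i$, which is fixed by $A$. This gives
$$
\rho(f)v=v+(c-1)\rho(f_y)e_0.
$$
Comparing coefficients of $e_0$, we find that $\beta_\sigma(A,C)=c^{\kappa_n}$.

The characteristic polynomials of $A$ and $AC$ are $s^n-1$ and $s^n-c$, and $\G(1)=1$. So Theorem~\ref{thm:kv} says that $c^{\kappa_n}=N_n\G(c)/N_n(c)$, or
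\begin{equation}
\label{eqn:norm}
N_n(c)=N_n\,\G(c)\,c^{-\kappa_n}.
\end{equation}
Putting $c=s^n$ gives (\ref{eqn:gauss}). \qed

\section{Curves of Higher Genus}

In this section we prove Corollary~\ref{cor:genus}. Write $\approx$ for equality of functions of $\rho:U\to\GL_r(\cO)$ up to a factor $\epsilon^r\det\rho(w)$, where $\epsilon$ and $w$ do not depend on $\rho$. By Lemma~\ref{lem:monomial}(1), the choice of bases of the two discrete fundamental groups affects the Jacobian only by such a factor. Let $U'=\sigma^{-1}(U)$. Realize $\Ind\rho$ as the module of functions $\varphi:\Fhat_2\to V$ with $\varphi(ut)=\rho(u)\varphi(t)$ for $u\in U$.

\begin{lemma}
We have $J(\sigma|_{U'},\rho)\approx J(\sigma,\Ind\rho)$.
\end{lemma}

\begin{proof}
The cover $Y$ retracts onto a finite graph that covers the figure eight. The modules $\Ind\rho$ and $Z(\Ind\rho)$ are its cellular $0$-cochains and $1$-cochains with coefficients in $\rho$. Let $I(\rho)\subset\Ind\rho$ consist of the functions that vanish at $1$. There is an exact sequence
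$$
0\to I(\rho)\to Z(\Ind\rho)\to Z(\rho)\to0.
$$
The first map is the coboundary, and the second takes $c$ to $u\mapsto c(u)(1)$.

Choose a maximal tree in the graph, and use the corresponding Schreier coset representatives and basis. Each $1$-cochain is uniquely the sum of the coboundary of an element of $I(\rho)$ and a cochain that vanishes on the tree. The reduced incidence matrix of a tree has determinant $\pm1$. So the sequence respects volume elements up to $(\pm1)^r$. The same holds for the representation $\rho\sigma$ of $U'$.

The map $\varphi\mapsto\varphi\circ\sigma$ identifies $(\Ind\rho)\circ\sigma$ with $\Ind(\rho\sigma)$, and $I(\rho)$ with $I(\rho\sigma)$. Its matrix has one non-zero block in each block row and column. These blocks have the form $\rho(u)$, with $u$ independent of $\rho$. So both identifications have determinant $\approx1$. With them, $\sigma$ maps the first exact sequence to the second. Taking determinants gives the result.
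\end{proof}

Let $z=(xy)^{-1}$, and recall that $g(s)=1/\G(s^{-1})$. By (\ref{eqn:reflection}), $[\lambda]_s\G(s)=\lambda s^mg(s)$. So Proposition~\ref{prop:homological} and Theorem~\ref{thm:kv} give
$$
J(\sigma,\Ind\rho)\approx\prod_{t\in\{x,y,z\}}\det g\big((\Ind\rho)(t)\big).
$$
The characteristic polynomial of $(\Ind\rho)(t)$ is $\prod_i\det(s^{n_i}-\rho(\gamma_i))$. Here $i$ runs over the punctures of $Y$ above the puncture that $t$ encircles, and $n_i$ is the ramification index. By (\ref{eqn:norm}),
$$
\prod_{s^n=c}g(s)=N_n^{-1}c^{-\kappa_n}g(c).
$$
Applying this to each eigenvalue $c$ of each $\rho(\gamma_i)$, we obtain
$$
J(\sigma,\Ind\rho)\approx\prod_{i=1}^h\det g(\rho(\gamma_i)).
$$
Together with the lemma, this proves Corollary~\ref{cor:genus}. \qed

\section{Zapponi's Invariant}

In this section we prove Theorem~\ref{thm:flowers} by applying Theorem~\ref{thm:kv} to a permutation representation. We first evaluate the constants $N_n$.

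\begin{lemma}
\label{lem:signs}
Set $\eta=(-1)^{\kappa_2}\G(-1)$. For all $d,k\ge1$,
$$
\kappa_{dk}=\kappa_d+\kappa_k\quad\text{and}\quad N_d=(-1)^{\kappa_d}\eta^{d-1}.
$$
If $n$ is odd, multiplication by $\lambda$ permutes $\Z/n$ with sign $(-1)^{\kappa_n+m(n-1)/2}$.
\end{lemma}

\begin{proof}
Two applications of (\ref{eqn:norm}) give
$$
N_{dk}(c)=\prod_{s^k=c}N_d(s)=(-1)^{(k-1)\kappa_d}N_d^kN_k\,\G(c)\,c^{-\kappa_d-\kappa_k}.
$$
Compare this with (\ref{eqn:norm}) for $dk$. We find that $\kappa_{dk}=\kappa_d+\kappa_k$ and $N_{dk}=(-1)^{(k-1)\kappa_d}N_d^kN_k$. Computing $N_{2d}$ in both orders gives
$$
(-1)^{\kappa_d}N_d^2N_2=(-1)^{(d-1)\kappa_2}N_2^dN_d.
$$
As $N_2=\G(-1)$, this is the formula for $N_d$.

Let $n$ be odd, and let $\zeta$ be a primitive $n$th root of unity. Let $H\subset\Z/n$ be the set $\{1,\dots,(n-1)/2\}$. By (\ref{eqn:reflection}),
$$
N_n=\prod_{t\in H}\G(\zeta^{2t})\G(\zeta^{-2t})=\prod_{t\in H}\lambda\,\frac{\zeta^t-\zeta^{-t}}{\zeta^{\lambda t}-\zeta^{-\lambda t}}=(-1)^\ell\lambda^{(n-1)/2},
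$$
where $\ell$ is the number of $t\in H$ with $\lambda t\notin H$. Multiplication by $\lambda$ commutes with $t\mapsto-t$, so its sign is $(-1)^\ell$. Finally, (\ref{eqn:reflection}) at $s=-1$ gives $\eta^2=(-1)^m\lambda$. Comparing the two formulas for $N_n$ proves the last claim.
\end{proof}

A dessin is a finite set $E$ of edges with a transitive action of $\Fhat_2$. Its black vertices, white vertices and faces are the orbits of $x$, $y$ and $xy$. The dessin $T^\sigma$ has the same edges as $T$, with $x$ and $y$ replaced by $x^\lambda$ and $f^{-1}y^\lambda f$. So it has the same black vertices, and its white vertices are the sets $f^{-1}v$, where $v$ is a white vertex of $T$.

Let $T$ be a flower. Then $T^\sigma$ is connected and has $|E|+1$ vertices, so it is a tree. Its black vertices other than the centre are leaves, so it is a flower of the same type. Note that $|E|=a_1+\dots+a_n$.

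Let $\rho$ be the permutation representation on $\cO^E$ defined by $T$. We compute $\det\rho(\psi_\sigma)$ in two ways.

First, a plane tree has one face. So if $d(v)$ is the valency of the vertex $v$, Theorem~\ref{thm:kv} gives
$$
\det\rho(\psi_\sigma)=N_{|E|}^{-1}\prod_vN_{d(v)}.
$$
We have $\sum_v(d(v)-1)=|E|-1$, so the powers of $\eta$ in Lemma~\ref{lem:signs} cancel. We also have $|E|\prod_vd(v)=nM$. Therefore
\begin{equation}
\label{eqn:tree}
\det\rho(\psi_\sigma)=(-1)^{\kappa_n+\kappa_M}.
\end{equation}

Second, let $S=\rho(f^{-1}\psi_\sigma)$, which has the same determinant. Since
$$
\psi_\sigma=f-f_x(x-1)=1+f_y(y-1),
$$
the operator $S$ fixes each $x$-invariant vector and acts as $f^{-1}$ on each $y$-invariant vector. So it fixes every edge that ends in a black leaf. It takes the sum of the edges at a white vertex of $T$ to the sum of the edges at the corresponding white vertex of $T^\sigma$.

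Write the edges at the centre as $e_t=x^te_0$, for $t\in\Z/n$. Suppose that $e_t$ ends at the white vertex of valency $a_{\pi(t)}$ in $T$, and at that of valency $a_{\pi'(t)}$ in $T^\sigma$. Modulo the span of the edges that end in black leaves, $S$ takes $e_{\pi^{-1}(i)}$ to $e_{\pi'^{-1}(i)}$. Hence
$$
\det\rho(\psi_\sigma)=\sgn\pi\,\sgn\pi'.
$$

Now $\sgn T=\sgn\pi$. The cyclic order at the centre of $T^\sigma$ is given by $x^\lambda$. So $\sgn T^\sigma$ is $\sgn\pi'$ times the sign of multiplication by $\lambda$ on $\Z/n$. By (\ref{eqn:tree}) and Lemma~\ref{lem:signs},
$$
\sgn T^\sigma\,\sgn T=(-1)^{\kappa_M+m(n-1)/2}.
$$
If $(-1)^{(n-1)/2}M$ is a square, then $(n-1)/2$ is even, and $\kappa_M$ is even by additivity. This proves Theorem~\ref{thm:flowers}. \qed

\section{Fermat Jacobians}
\label{sec:fermat}

In this section we prove Corollary~\ref{cor:fermat}. By duality we may work with the first cohomology of the Fermat curve. Identify $\mu_N(\cO)$ with the complex $N$th roots of unity, and write $a=e^{2\pi i\langle a\rangle}$ with $0\le\langle a\rangle<1$. Define functions $\vartheta_a:(\Z/N)^\times\to\Q$ by
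$$
\vartheta_1=0,\qquad\vartheta_a(t)=\langle a^t\rangle-\tfrac12\quad(a\ne1).
$$
We use three classical facts.
\begin{enumerate}
\item The first cohomology is a sum of eigenlines for $(\Z/N)^2$, one for each $(a,b)\in\mu_N^2$ with $a,b,ab\ne1$. The Mumford--Tate group $\MT$ is the subtorus of the corresponding diagonal torus generated by the Galois conjugates of the Hodge cocharacter. These can be indexed by $t\in(\Z/N)^\times$ so that their weights on the $(a,b)$ line are $(\vartheta_a+\vartheta_b-\vartheta_{ab})(t)+\frac12$.

\item An open subgroup of $G_\Q$ maps onto an open subgroup of $\MT(\Q_p)$. This is the Mumford--Tate conjecture for abelian varieties with complex multiplication \cite{pohlmann}.

\item Let $\varphi$ map $\mu_N$ to a $\Q$-vector space. Suppose that $\varphi(a^{-1})=-\varphi(a)$, and that $\sum_{s^d=c}\varphi(s)=\varphi(c)$ whenever $d\mid N$ and $c\in\mu_{N/d}$. Then every linear relation among the $\vartheta_a$ holds among the $\varphi(a)$ \cite{koblitz-ogus}, \cite[Ch.~12]{washington}.
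\end{enumerate}

Let $\sigma$ lie in the open subgroup of $\GT$ where $\lambda\equiv1\bmod N$. Then $\sigma$ preserves each eigenline. The $(a,b)$ line is the first cohomology of $\Fhat_2$ with coefficients in the character $\rho=(a,b)$. This is the quotient of $Z(\rho)\otimes\Q$ by the coboundaries, on which $\sigma$ acts trivially. As $[\lambda]_a=[\lambda]_b=1$, Proposition~\ref{prop:homological} shows that $\sigma$ acts on the line by $\beta_\sigma(a,b)$.

Let $L:\cO^\times\to\cO^\times\otimes\Q$ be the natural map, with target written additively. Set
$$
\varphi(1)=0,\qquad\varphi(a)=L(\G(a))-\tfrac12L(\lambda)\quad(a\ne1).
$$
By (\ref{eqn:reflection}), $\varphi$ is odd and $L(N_d)=\frac{d-1}2L(\lambda)$ for $d\mid N$. The remaining hypothesis of (3) follows from (\ref{eqn:norm}) when $c\ne1$, and from oddness when $c=1$. Moreover,
$$
L(\beta_\sigma(a,b))=\varphi(a)+\varphi(b)-\varphi(ab)+\tfrac12L(\lambda).
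$$

Let $\chi$ be a character of the diagonal torus that is trivial on $\MT$, with exponents $k_{a,b}$. By (1),
$$
\sum k_{a,b}\big(\vartheta_a+\vartheta_b-\vartheta_{ab}+\tfrac12\big)=0.
$$
The $\vartheta_a$ are odd functions of $t$. So $\sum k_{a,b}=0$ and $\sum k_{a,b}(\vartheta_a+\vartheta_b-\vartheta_{ab})=0$. By (3), $L(\chi(\sigma))=0$. Thus $\chi(\sigma)$ is one of the finitely many roots of unity in $\Q_p(\mu_N)$.

Finitely many such characters define $\MT$. Hence an open subgroup of $\GT$ maps into $\MT(\Q_p)$. Its image is compact, and by (2) it contains an open subgroup of $\MT(\Q_p)$ that comes from $G_\Q$. The index is therefore finite. \qed

\begin{thebibliography}{99}

\bibitem{aet} A.~Alekseev, B.~Enriquez, C.~Torossian: {\em Drinfeld associators, braid groups and explicit solutions of the Kashiwara--Vergne equations}, Publ.\ Math.\ IH\'ES 112 (2010), 143--189.

\bibitem{akkn} A.~Alekseev, N.~Kawazumi, Y.~Kuno, F.~Naef: {\em The Goldman--Turaev Lie bialgebra in genus zero and the Kashiwara--Vergne problem}, Adv.\ Math.\ 326 (2018), 1--53.

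\bibitem{at} A.~Alekseev, C.~Torossian: {\em The Kashiwara--Vergne conjecture and Drinfeld's associators}, Ann.\ of Math.\ 175 (2012), 415--463.

\bibitem{anderson} G.~Anderson: {\em The hyperadelic gamma function}, Invent.\ Math.\ 95 (1989), 63--131.

\bibitem{drinfeld} V.~Drinfeld: {\em On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\Q}/\Q)$}, Leningrad Math.\ J.\ 2 (1991), 829--860.

\bibitem{enriquez} B.~Enriquez: {\em Quasi-reflection algebras and cyclotomic associators}, Selecta Math.\ 13 (2007), 391--463. arXiv:math/0408035.

\bibitem{furusho} H.~Furusho: {\em Geometric and arithmetic subgroups of the Grothendieck--Teichm\"uller group}, Math.\ Res.\ Lett.\ 10 (2003), 97--108.

\bibitem{hain} R.~Hain: {\em Hodge theory of the Turaev cobracket and the Kashiwara--Vergne problem}, arXiv:1807.09209.

\bibitem{horel} G.~Horel: {\em Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv.\ Math.\ 321 (2017), 326--390.

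\bibitem{ihara:emb} Y.~Ihara: {\em On the embedding of $\mathrm{Gal}(\overline{\Q}/\Q)$ into $\GT$}, in The Grothendieck Theory of Dessins d'Enfants, London Math.\ Soc.\ Lecture Note Ser.\ 200, 1994.

\bibitem{ihara:1} Y.~Ihara: {\em On beta and gamma functions associated with the Grothendieck--Teichm\"uller group}, in Aspects of Galois Theory, London Math.\ Soc.\ Lecture Note Ser.\ 256, 1999, 144--179.

\bibitem{ihara:2} Y.~Ihara: {\em On beta and gamma functions associated with the Grothendieck--Teichm\"uller group II}, J.\ Reine Angew.\ Math.\ 527 (2000), 1--11.

\bibitem{koblitz-ogus} N.~Koblitz, A.~Ogus: {\em Algebraicity of some products of values of the $\Gamma$ function}, Proc.\ Sympos.\ Pure Math.\ 33, part 2, 1979, 343--346.

\bibitem{laumon} G.~Laumon: {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ.\ Math.\ IH\'ES 65 (1987), 131--210.

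\bibitem{lochak-schneps} P.~Lochak, L.~Schneps: {\em Open problems in Grothendieck--Teichm\"uller theory}, Proc.\ Sympos.\ Pure Math.\ 74, 2006, 165--186.

\bibitem{pohlmann} H.~Pohlmann: {\em Algebraic cycles on abelian varieties of complex multiplication type}, Ann.\ of Math.\ 88 (1968), 161--180.

\bibitem{schneps} L.~Schneps: {\em Dessins d'enfants on the Riemann sphere}, in The Grothendieck Theory of Dessins d'Enfants, London Math.\ Soc.\ Lecture Note Ser.\ 200, 1994.

\bibitem{stein} M.~Stein: {\em Surjective stability in dimension $0$ for $K_2$ and related functors}, Trans.\ Amer.\ Math.\ Soc.\ 178 (1973), 165--191.

\bibitem{washington} L.~Washington: {\em Introduction to Cyclotomic Fields}, second edition, Springer, 1997.

\bibitem{waterhouse} W.~Waterhouse: {\em Principal homogeneous spaces and group scheme extensions}, Trans.\ Amer.\ Math.\ Soc.\ 153 (1971), 181--189.

\bibitem{weibel} C.~Weibel: {\em The $K$-book}, Grad.\ Stud.\ Math.\ 145, Amer.\ Math.\ Soc., 2013.

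\bibitem{zapponi} L.~Zapponi: {\em Fleurs, arbres et cellules: un invariant galoisien pour une famille d'arbres}, Compositio Math.\ 122 (2000), 113--133.

\end{thebibliography}

\end{document}
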